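\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\DeclareMathOperator{\cnx}{div}
\def\xR{\mathbf{R}}
\def\xC{\mathbf{C}}
\def\xT{\mathbf{T}}
\def\ve{\mathbf{e}}
\def\vg{\mathbf{g}}
\def\vY{\mathbf{Y}}
\def\eps{\varepsilon}
\def\mez{\frac12}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\cP{\mathcal{P}}
\numberwithin{equation}{section}

\begin{document}

\title[Analyticity and unique continuation for water waves]{Propagation of analyticity and unique continuation for water waves with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

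\begin{abstract}
We study irrotational water waves with surface tension, in any dimension, with no smallness condition and no assumption on the bottom. Our main result is that if the free surface is analytic in space and time near one point, then at the same instant it is analytic near all its points. This happens if and only if the velocity, or the particle trajectories, are analytic in time in some submerged ball. We deduce a unique continuation property which involves the surface alone: a wave of finite energy whose surface is motionless on an arbitrarily small open set of space-time is identically zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article deals with a perfect incompressible liquid in irrotational motion, bounded in part by a free surface. We write $X=(x,y)\in\xR^d\times\xR$ with $d\ge1$, and denote by $\nabla$ and $\nabla_X$ the gradients in $x$ and in $X$. The liquid fills an open set $\Omega\subset\xR_t\times\xR^{d+1}_X$ whose sections $\Omega_t$ are connected. Its velocity $u$ is continuous in $\Omega$, divergence free and curl free. The free surface is a subset $\Sigma$ of $\partial\Omega$, with sections $\Sigma_t$, on which we make a local assumption.

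\begin{itemize}
\item[\textbf{H)}] Near each point of $\Sigma$, after a rigid motion of $\xR^{d+1}$,
$$
\Omega=\{y<\eta(t,x)\},\qquad \Sigma=\{y=\eta(t,x)\},\qquad u=\nabla_X\phi .
$$
The functions $\eta$ and $\phi$ are $C^1$ up to the boundary, and $\eta(t,\cdot)$, $\phi(t,\cdot)$ are bounded in the H\"older space $C^r$ for some $r>2$.
\end{itemize}
In such a chart, the equations are
\begin{equation}\label{ww}
\left\{
\begin{aligned}
&\Delta_X\phi=0&&\text{in }\Omega,\\
&\partial_t\eta=\partial_y\phi-\nabla\eta\cdot\nabla\phi&&\text{on }\Sigma,\\
&\partial_t\phi+\tfrac12|\nabla_X\phi|^2+\vg\cdot X=\kappa H(\eta)&&\text{on }\Sigma,
\end{aligned}
\right.
\end{equation}
where $\vg$ is a constant vector, possibly zero, $\kappa>0$, and $H(\eta)=\cnx\big(\nabla\eta/\sqrt{1+|\nabla\eta|^2}\big)$. After a change of time scale we may take $\kappa=1$. We call $(\Omega,\Sigma,u)$ a \emph{classical solution}. Nothing is required on $\partial\Omega\setminus\Sigma$ or at infinity, so overhanging waves, drops, bubbles and waves in a tank are all allowed.

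The main example is a graph over $\xR^d$ above a fixed impermeable bottom, with $\vg=(0,g)$ and $g>0$. In terms of $\psi=\phi|_\Sigma$ and of the Dirichlet--Neumann operator $G(\eta)$, the system is then
\begin{equation}\label{zcs}
\left\{
\begin{aligned}
&\partial_t\eta=G(\eta)\psi,\\
&\partial_t\psi+g\eta-H(\eta)+\mez|\nabla\psi|^2-\mez\frac{(\nabla\eta\cdot\nabla\psi+G(\eta)\psi)^2}{1+|\nabla\eta|^2}=0.
\end{aligned}
\right.
\end{equation}
Alazard, Burq and Zuily \cite{ABZ1} proved local existence and uniqueness of solutions
\begin{equation}\label{sob}
(\eta,\psi)\in C^0\big([0,T];H^{s+\mez}(\xR^d)\times H^s(\xR^d)\big),\qquad s>2+d/2,
\end{equation}
for any bottom such that the fluid domain is connected and contains a strip of fixed width below the surface. We keep this assumption when we refer to \eqref{sob}.

Suppose that such a wave is seen to be flat, or only motionless, on a small window during a short time. Is the whole liquid at rest? The answer is known to be positive if the velocity also vanishes on the window (Kenig, Ponce and Vega \cite{KPV}, Kirkeby \cite{Ki}). In that case both Cauchy data of $\nabla_X\phi$ vanish, and one applies unique continuation for the Laplacian. For the equations linearized at a flat state the surface alone suffices, and this fact is used in control theory \cite{Zhu,DZ}.

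To our knowledge the nonlinear question has remained open. The difficulty is that there is no local obstruction. On a flat patch, \eqref{zcs} reduces to $G(\eta)\psi=0$ and $\partial_t\psi+\mez|\nabla\psi|^2=0$, and every analytic germ $\psi|_{t=0}$ produces a local flow with a flat surface. One must therefore understand what happens at the edge of the patch. We shall show that there is no edge, as a consequence of a general regularity theorem.

Throughout, \emph{analytic} means real analytic in time and space jointly, unless a variable is specified. We say that $\Sigma$ is analytic near a point if $\eta$ is. Here is our first result.

\begin{theo}\label{main}
Let $d\ge1$. Consider a classical solution and a time $t_0$ with $\Sigma_{t_0}\neq\emptyset$. The following properties are equivalent.
\begin{enumerate}[(i)]
\item $\Sigma$ is analytic near one point of $\Sigma_{t_0}$.
\item For all $X$ in some non-empty open subset of $\Omega_{t_0}$, the function $t\mapsto u(t,X)$ is analytic at $t_0$.
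\item For all $X$ in some non-empty open subset of $\Omega_{t_0}$, the trajectory of the particle located at $X$ at time $t_0$ is analytic at $t_0$.
\item Near every point of $\Sigma_{t_0}$, the surface $\Sigma$ is analytic and $u$ extends analytically across it.
\end{enumerate}
\end{theo}

\begin{rema}
Surface tension cannot be dropped from the argument. A linear wave in deep water is a superposition of the modes $\exp(ix\cdot\xi+|\xi|y\pm it\omega(\xi))$, with $\omega^2=g|\xi|+\kappa|\xi|^3$. If $\kappa=0$ then $\omega(\xi)=o(|\xi|)$, so every linear wave of finite energy satisfies (ii), however rough its surface.
\end{rema}

Our second result answers the question above.

\begin{theo}\label{uc}
Consider a classical solution for which each $\Sigma_t$ is connected. If the normal velocity of the surface vanishes on a relatively open subset $\mathcal O$ of $\Sigma$, then it vanishes on all of $\Sigma_t$ whenever $\Sigma_t$ meets $\mathcal O$.
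\end{theo}

\begin{coro}\label{holm}
Let $(\eta,\psi)$ be a solution of \eqref{zcs} satisfying \eqref{sob}, and let $O\subset\,]0,T[\,\times\xR^d$ be open and non-empty.
\begin{enumerate}[(a)]
\item If $\partial_t\eta=0$ on $O$, then $(\eta,\psi)=0$.
\item If $\eta$ is analytic on $O$, then $(\eta,\psi)$ is the only solution in the class \eqref{sob}, over the same bottom, whose elevation on $O$ is $\eta$.
\end{enumerate}
\end{coro}

Theorem~\ref{uc} is the form of unique continuation needed to study damping by an absorbing beach, and it gives the following conditional result.

\begin{coro}\label{damp}
Consider \eqref{zcs} on $\xT^d$, over the flat bottom $y=-h_0$, with $-\chi_0\partial_t\eta$ on the right-hand side of the second equation. Here $\chi_0\in C^\infty(\xT^d)$ is non-negative and not identically zero. Let $s>2+d/2$, and let $(\eta,\psi)\in C^0([0,+\infty[;H^{s+\mez}\times H^s)$ be a solution with $\int\eta\,dx=0$ and $\inf(\eta+h_0)>0$. If $(\eta,\nabla\psi)$ is bounded in $H^{s+\mez}\times H^{s-1}$, then it tends to $0$ in $H^{s'+\mez}\times H^{s'-1}$ for all $s'<s$.
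\end{coro}

Let us compare these statements with earlier work. Laurent and Loyola \cite{LL,Lo} proved that analyticity in time propagates for semilinear wave, plate and Schr\"odinger equations, starting from a region which satisfies an observability condition such as geometric control. Theorem~\ref{main} concerns a quasilinear system and starts from an arbitrary open set. For steady capillary surfaces, analyticity was known \cite{CM,KN}. Corollary~\ref{holm}\,(b) is a Holmgren theorem, a type of result which is false for general nonlinear analytic systems \cite{Me}. Property (iii) always holds for classical Euler flows without boundary or inside fixed analytic walls \cite{Se,Sh,GST}. Under a capillary surface, we see that it fails as soon as the surface has one singular point. Finally, Alazard \cite{Al} proved exponential decay for $d=1$, for a class of dampers and under explicit smallness conditions on $\eta$. Corollary~\ref{damp} gives no rate, but allows any dimension, amplitude and damping region. We do not treat the case $\kappa=0$, and we do not remove the analyticity assumption from Corollary~\ref{holm}\,(b).

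The proof compares two ways of measuring a time derivative. According to the symmetrization of \cite{ABZ1}, the system behaves like a Schr\"odinger equation of order $3/2$, so that $\partial_t$ has the weight of $3/2$ space derivatives. On the other hand, we prove in \S\ref{S2} that under assumption (ii), harmonicity forces $\partial_t$ to weigh at most $\gamma$ space derivatives, for every $\gamma>1$, up to the free surface. For $\gamma<3/2$ the time derivatives thus become lower order terms in an elliptic system. This gives smoothness in \S\ref{S3} and analyticity in \S\ref{S4}. Theorem~\ref{main} is proved in \S\ref{S5}, and its consequences in \S\ref{S6}.

Several classical ideas enter the argument. Lemma~\ref{interior} is a variant of the Bernstein--Siciak theorem on separate analyticity \cite{Si}. Proposition~\ref{formula} is an explicit form of the Hartogs--Lewy method of analytic discs. In \S\ref{S4} we use the parameter trick of Angenent \cite{An}, localized as in \cite{EPS}.

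\section{Harmonic functions depending on time}\label{S2}

\subsection{Propagation inside the liquid}

\begin{lemm}\label{interior}
Let $D\subset\xR\times\xR^{d+1}$ be open, with $D_{t_0}$ connected, and let $v\in C^0(D)$ be harmonic in $X$. Assume that $v(\cdot,X)$ is analytic at $t_0$ for all $X$ in a non-empty open subset of $D_{t_0}$. Then $v$ is analytic near each point of $\{t_0\}\times D_{t_0}$.
\end{lemm}

\begin{proof}
Call a closed ball $B\subset D_{t_0}$ \emph{good} if there are $\rho,M>0$ such that, for all $X\in B$, the function $v(\cdot,X)$ extends holomorphically to the disc $|t-t_0|<\rho$ with modulus at most $M$. For fixed $\rho$ and $M$ this is a closed condition on $X$, by Montel's theorem. Baire's theorem therefore provides a good ball. On a good ball the extension is continuous in $X$, by Vitali's theorem, and has the mean value property. Poisson's formula then shows that $v$ is analytic near $(t_0,X)$ for each interior point $X$.

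By connectedness, it is enough to prove the following. If $\overline B(X_0,r_0)$ is good, $r_0<r_1<r_2$ and $\overline B(X_0,r_2)\subset D_{t_0}$, then $\overline B(X_0,r_1)$ is good.

We may assume that $|v|\le M$ on $[t_0-\rho,t_0+\rho]\times\overline B(X_0,r_2)$. Let $v_m(t,\cdot)$ be the spherical harmonic component of degree $m$ of $v(t,X_0+r_0\,\cdot)$. It is holomorphic in $t$. It is bounded by $CM(1+m)^d$ on the disc, and by $CM(1+m)^d(r_0/r_2)^m$ on the real diameter. Given $\eps>0$, the two constants theorem in each half disc gives
$$
|v_m(t,\cdot)|\le CM(1+m)^d(r_0/r_2)^{(1-\eps)m}\qquad\text{for }|t-t_0|<\rho(\eps).
$$
For $\eps$ small, the series $\sum_m(\varrho/r_0)^mv_m(t,W)$ converges uniformly for $\varrho\le r_1$, $|W|=1$ and $|t-t_0|<\rho(\eps)$. Its sum extends $v(t,X_0+\varrho W)$.
\end{proof}

\subsection{Complex points below the surface}\label{setup}

In the rest of this section we work in a chart as in \textbf{H)}, and \emph{we assume that $\phi$ is analytic in the fluid part of the chart}. After a translation and a rotation, the point under study is the origin and $\nabla\eta(0,0)=0$. We set $\ve=(0,1)\in\xR^d\times\xR$, and call $\delta=\eta(t,x)-y$ the depth of a point.

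Fix $\gamma\in\,]1,3/2[$ and set
$$
\theta=\frac{\pi}{2\gamma}<\frac\pi2,\qquad q=\sin\theta,\qquad S=\{\zeta\in\xC\setminus\{0\}:|\arg\zeta|\le\theta\}.
$$
Fix also $q<q_1<q_2<1$. For $\zeta\in S$ let $\lambda(\zeta)=|\zeta|/\cos\theta$. Then $|\zeta-\lambda(\zeta)|\le q\lambda(\zeta)$.

If $W\in\xR^{d+1}$ makes an angle $a$ with $\ve$, and $\mu\in\xC$ satisfies $|\mu|<|W|$, then
\begin{equation}\label{nonzero}
(W-\mu\ve)\cdot(W-\mu\ve)=(|W|-\mu e^{ia})(|W|-\mu e^{-ia})\notin\,]-\infty,0],
\end{equation}
because both factors have positive real part. Hence, by Poisson's formula, a function harmonic near a ball $\overline B(X_0,q_1\lambda)$ extends holomorphically to a neighborhood of $\{X_0+\mu\ve:|\mu|\le q\lambda\}$. On this set it is bounded by a constant times its supremum on the ball.

Let $\nu>0$ be a small constant depending only on $d$ and $\gamma$. Choose $R>0$ so small that $\ell=4R/\cos\theta\le1$, that
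\begin{equation}\label{flat}
|\nabla\eta|+\ell^{\gamma-1}|\partial_t\eta|+\ell|\nabla^2\eta|\le\nu\quad\text{on } Q_0=\{|t|\le2\ell,\ |x|\le2\ell\},
\end{equation}
and that the chart contains the points above $Q_0$ with $0\le\delta\le2\ell$.

Let $(t,Y)\in\Sigma$ with $|t|,|Y|\le\ell$. Let $\zeta\in S$ with $|\zeta|\le2R$, put $\lambda=\lambda(\zeta)$, and let $t'$ be real with
\begin{equation}\label{adm}
|t'-t|\le\lambda^\gamma .
\end{equation}
By \eqref{flat}, the ball $\overline B(Y-\lambda\ve,q_1\lambda)$ lies in $\Omega_{t'}$, at depth at least $(1-q_1-2\nu)\lambda\ge c\lambda$. So for any derivative $v=\partial_X^\alpha\phi$, the quantity $v(t',Y-\zeta\ve)$ is well defined, and
\begin{equation}\label{poisson}
|v(t',Y-\zeta\ve)|\le C\sup\big\{|v(t',X)|:X\in\overline B(Y-\lambda\ve,q_1\lambda)\big\}.
\end{equation}
There is no ambiguity in the definition, since we continue from real $\zeta$ across discs centered on the real axis. Moreover $\phi$ is analytic near $\{t'\}\times\overline B(Y-\lambda\ve,q_1\lambda)$. Thus $v(t',Y-\zeta\ve)$ is holomorphic in $(t',Y,\zeta)$ near each such point.

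By compactness, there is $\rho_0\in\,]0,\ell]$ such that this function is holomorphic for complex $|t'|,|Y|<2\rho_0$ and for $\zeta$ near the discs $|\zeta-\lambda|\le q\lambda$ with $R\le\lambda\le\ell/2$. We fix $\eps\in\,]0,1/4]$ with $4\eps R^\gamma<\rho_0$.

\subsection{An integral formula for time derivatives}

Let $\Gamma$ be the positively oriented boundary of $\{\zeta\in S:|\zeta|\le R\}$. It consists of two segments, whose union we denote by $\Gamma_1$, and of an arc $\Gamma_2$. For $0<\sigma\le R/2$ we set
$$
dm_\sigma(\zeta)=\frac1{2\pi i}\,\frac{2\sigma\,d\zeta}{\zeta^2-\sigma^2},\qquad
\tau(\sigma,\omega,\zeta)=\eps\sigma^\gamma\cos\omega+i\eps\zeta^\gamma\sin\omega .
$$
Since $|\zeta\pm\sigma|\ge c\max(|\zeta|,\sigma)$ on $\Gamma$, the total variation of $m_\sigma$ on $\Gamma$ is bounded uniformly in $\sigma$. The angle $\theta$ has been chosen so that \emph{$\tau$ is real for $\zeta\in\Gamma_1$}.

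\begin{prop}\label{formula}
Let $v=\partial_X^\alpha\phi$, $j\ge1$, $0<\sigma\le R/2$, and $(t,Y)\in\Sigma$ with $|t|,|Y|<\rho_0$. Then
\begin{equation}\label{key}
\partial_t^jv(t,Y-2\sigma\ve)=\frac{j!}{(\eps\sigma^\gamma)^j}\int_0^{2\pi}\!\!\int_\Gamma e^{-ij\omega}\,v\big(t+\tau,Y-(\sigma+\zeta)\ve\big)\,dm_\sigma(\zeta)\,\frac{d\omega}{2\pi}.
\end{equation}
\end{prop}

\begin{proof}
For real $a,b$ with $|a+ib|<2\eps\sigma^\gamma$, consider
$$
J(a,b)=\int_\Gamma v\big(t+a+ib(\zeta/\sigma)^\gamma,\,Y-(\sigma+\zeta)\ve\big)\,dm_\sigma(\zeta).
$$
For $\zeta\in\Gamma$ we have $\sigma+\zeta\in S$ and $\max(\sigma,|\zeta|)\le|\sigma+\zeta|\le2R$. The time increment $a+ib(\zeta/\sigma)^\gamma$ has modulus at most $2\eps(\sigma^\gamma+|\zeta|^\gamma)$. On $\Gamma_1$ it is real and satisfies \eqref{adm} with $\lambda=\lambda(\sigma+\zeta)$. On $\Gamma_2$ its modulus is less than $\rho_0$. By \S\ref{setup}, $J$ is therefore well defined and real analytic in the disc $|a+ib|<2\eps\sigma^\gamma$.

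Now $v(t',Y-(\sigma+\zeta)\ve)$ is holomorphic in $(t',\zeta)$ near the product of $\{t\}$ and of the closed sector bounded by $\Gamma$. So for $(a,b)$ near $(0,0)$, the integrand is holomorphic inside the sector and continuous on its closure. The residue at $\zeta=\sigma$ gives
$$
J(a,b)=v(t+a+ib,Y-2\sigma\ve).
$$
Thus $J$ satisfies the Cauchy--Riemann equation near the origin, and hence in the whole disc. Cauchy's formula on the circle of radius $\eps\sigma^\gamma$ is \eqref{key}.
\end{proof}

For non-integer $r>0$, we denote by $\cC^r$ the class of functions whose $C^r$ norm in the space variables, up to the boundary, is locally bounded uniformly in time. For a continuous function of this class, the space derivatives of order less than $r$ are continuous in all variables, by interpolation.

\begin{coro}\label{weight}
Assume that $\phi\in\cC^r$, and that $r-j\gamma$ is positive and not an integer. Then $\partial_t^j\phi\in\cC^{r-j\gamma}$ near the origin.
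\end{coro}

\begin{proof}
Let $|\alpha|=m>r$ and $v=\partial_X^\alpha\phi$. Interior estimates for harmonic functions give $|v|\le C\delta^{r-m}$. By \eqref{poisson}, the integrand in \eqref{key} is $O(\sigma^{r-m})$ on $\Gamma_1$. It is bounded on $\Gamma_2$. Hence
$$
|\partial_X^\alpha\partial_t^j\phi|\le C\delta^{\,r-j\gamma-m}\qquad(|\alpha|=m).
$$
All derivatives of $\phi$ are bounded at a fixed positive depth. Integrating along vertical lines, as in the Hardy--Littlewood lemma, we obtain the result.
\end{proof}

\section{Smoothness of the free surface}\label{S3}

In this section and the next one, we assume property (ii) of Theorem~\ref{main}. Consider a chart around a point of $\Sigma_{t_0}$, with connected fluid sections, and a point $X_*\in\Omega_{t_0}$ in this chart. By Lemma~\ref{interior}, $u$ is analytic near $(t_0,X_*)$. We shrink the time interval and apply the lemma again at each time. This shows that $u$ is analytic in the fluid part of the chart.

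We replace $\phi$ by $\phi-\phi(t,X_*)$. Then $\phi$ is analytic there too, and \S\ref{S2} applies near each surface point of the chart. The dynamic condition becomes
\begin{equation}\label{bern}
H(\eta)=\cP|_\Sigma-c(t),\qquad \cP=\partial_t\phi+\mez|\nabla_X\phi|^2+\vg\cdot X,
\end{equation}
with $c$ continuous. We set $N=\partial_t\eta$, and we introduce the linearized mean curvature operator
$$
\cM f=\cnx\big(M(\nabla\eta)\nabla f\big),\qquad M(p)=\frac{(1+|p|^2)I-p\otimes p}{(1+|p|^2)^{3/2}},
$$
which is elliptic.

\begin{prop}\label{smooth}
In the chart, $\eta$, $N$, $\phi$, $\partial_t\phi$ and $\partial_t^2\phi$ belong to $\cC^r$ for all $r$. Moreover $c\in C^1$ and
\begin{equation}\label{diff}
\cM\partial_i\eta=(\partial_i\cP+\partial_i\eta\,\partial_y\cP)|_\Sigma,\qquad
\cM N=(\partial_t\cP+N\partial_y\cP)|_\Sigma-c'(t).
\end{equation}
\end{prop}

\begin{proof}
Assume that $\eta,\phi\in\cC^r$ for some non-integer $r>2$. We prove that they belong to $\cC^{\varrho+3}$ for some $\varrho>r-5/2$. This statement is local and invariant under rigid motions, so we may use the coordinates of \S\ref{setup}.

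Choose $\gamma$ close to $1$, so that $\varrho=r-2\gamma>\max(0,r-5/2)$ and neither $\varrho$ nor $r-\gamma$ is an integer. By Corollary~\ref{weight}, $\partial_t\phi\in\cC^{\varrho+1}$ and $\partial_t^2\phi\in\cC^\varrho$. Therefore $\cP\in\cC^{\varrho+1}$ and $\partial_t\cP\in\cC^\varrho$. In particular $\cP$ is $C^1$ in $(t,X)$ up to $\Sigma$. We now apply Schauder's estimates three times, at fixed $t$.

\textbf{a)} Equation \eqref{bern} is elliptic in $\eta$, with coefficients in $\cC^{r-1}$ and right-hand side in $\cC^{\varrho+1}$. Hence $\eta\in\cC^{\varrho+3}$.

\textbf{b)} The kinematic condition gives $N\in\cC^{r-1}$, so $\nabla\eta$ is $C^1$ in time. Integrating \eqref{bern} against a test function of $x$ with integral one, we see that $c\in C^1$. We may then differentiate \eqref{bern} in $t$, and this gives the second equation in \eqref{diff} in the weak sense. Its right-hand side is in $\cC^\varrho$. Hence $N\in\cC^{\varrho+2}$.

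\textbf{c)} The function $\phi$ solves a Neumann problem with boundary in $\cC^{\varrho+3}$ and datum in $\cC^{\varrho+2}$. Hence $\phi\in\cC^{\varrho+3}$.

Each such step gains more than half a derivative, so the proposition follows by induction. The first equation in \eqref{diff} is the derivative of \eqref{bern} in $x_i$.
\end{proof}

\section{Analyticity in the space variables}\label{S4}

We keep the assumptions of \S\ref{S3} and the notation of \S\ref{setup}, now with $\gamma=5/4$. Our goal is the following estimate.

\begin{prop}\label{anx}
Let $\psi=\phi|_\Sigma$. There is $C>0$ such that, for all $(t,x)$ in a neighborhood of the origin and all $\alpha\in\mathbf N^d$,
$$
|\partial_x^\alpha\eta|+|\partial_x^\alpha N|+|\partial_x^\alpha\psi|\le C^{|\alpha|+1}\alpha!\,.
$$
\end{prop}

For the proof, we first use \eqref{key} to replace the time derivatives in \eqref{diff} by small nonlocal operators which depend holomorphically on the unknowns. We then introduce a parameter in the resulting system.

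For a cylinder $Q$ in the variables $(t,x)$, we denote by $\cB^k(Q)$ the Banach algebra of continuous complex functions with
$$
\|f\|_k=\sup_t\|f(t)\|_{C^{k+1/2}}<+\infty.
$$
We use the same notation on $Q\times[-\ell,0]$, where the last variable $z$ counts as a space variable.

\subsection{Elimination of the time derivatives}

Let $Q_1=\{|t|\le\ell,\ |x|\le\ell\}$. Consider the maps $\vY\colon Q_0\to\xC^{d+1}$ with $\|\vY\|=\|\vY\|_2+\|\partial_t\vY\|_0<+\infty$. Among them, let $\mathcal U$ be the open set defined by
$$
\sup_{Q_0}\Big(|\nabla(\vY-(x,0))|+\ell^{\gamma-1}|\partial_t\vY|+\ell|\nabla^2\vY|\Big)<2\nu .
$$
By \eqref{flat}, $\mathcal U$ contains $\vY_0=(x,\eta)$.

\begin{prop}\label{elim}
Let $(f,j,m)$ be $(\partial_{X_i}\phi,1,2)$ or $(\phi,2,3)$, and let $0<\sigma_0\le R/2$. There exist a function $A$, holomorphic in a neighborhood $\mathcal V$ of the origin in $\xC\times\xC^{d+1}$, and a holomorphic map
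$$
\cK\colon\mathcal U\to\mathcal L\big(\cB^0(Q_0\times[-\ell,0]),\cB^0(Q_1)\big),
$$
with the following properties.
\begin{enumerate}[(i)]
\item $\|\cK(\vY)\|\le C\sigma_0^{1/2}(1+\|\vY\|)$, where $C$ does not depend on $\sigma_0$.
\item Suppose that $\vY\in\mathcal U$ is real, and that $\vY(t,\cdot)$ parametrizes the part of $\Sigma_t$ above $|x|\le2\ell$. Set $F(t,x,z)=(\partial_y^mf)(t,\vY(t,x)+z\ve)$. Then
$$
(\partial_t^jf)(t,\vY)=A(t,\vY)+\cK(\vY)F
$$
at all points of $Q_1$ where $(t,\vY(t,x))\in\mathcal V$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{a)} For $(t,Y)\in\Sigma$, Taylor's formula gives
\begin{align*}
\partial_t^jf(t,Y)&=\sum_{k<m}\frac{(2\sigma_0)^k}{k!}\,\partial_y^k\partial_t^jf(t,Y-2\sigma_0\ve)\\
&\quad+\frac{2^m}{(m-1)!}\int_0^{\sigma_0}\sigma^{m-1}\,\partial_t^jv(t,Y-2\sigma\ve)\,d\sigma,\qquad v=\partial_y^mf.
\end{align*}
We insert \eqref{key} in the integral. Since $m-j\gamma\ge1/2$, we obtain an integral in $(\sigma,\omega,\zeta)$ against a measure of total variation at most $C\sigma_0^{1/2}$. The finite sum and the contribution of $\Gamma_2$ are holomorphic in $(t,Y)$ near the origin, and we call their sum $A$. It remains to treat the values
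\begin{equation}\label{values}
v\big(t',Y-(\sigma+\zeta)\ve\big),\qquad t'=t+\tau,\quad\zeta\in\Gamma_1 .
\end{equation}
Here $\tau$ is real, does not depend on $(t,Y)$, and satisfies $|\tau|\le\lambda^\gamma$ with $\lambda=\lambda(\sigma+\zeta)\le\ell/2$.

\textbf{b)} Let $E$ be the usual fundamental solution of $\Delta_X$, and let $\vartheta\in C_0^\infty(B(0,q_2))$ be equal to $1$ near $\overline B(0,q_1)$. Let $\Xi$ be a real map on the closed unit ball which is close to the identity in $C^2$, and let $w$ be harmonic near $\Xi(\overline B(0,q_2))$. For real $\mu$ with $|\mu|\le q$, Green's formula gives
$$
w(\mu\ve)=-\int_{\Xi(\{q_1\le|W|\le q_2\})}w(Z)\,\Delta_Z\big[E(Z-\mu\ve)\,\vartheta(\Xi^{-1}(Z))\big]\,dZ .
$$
After the change of variables $Z=\Xi(W)$, this reads
\begin{equation}\label{green}
w(\mu\ve)=\int_{q_1\le|W|\le q_2}k\big(W,\mu,j^2\Xi(W)\big)\,w(\Xi(W))\,dW,
\end{equation}
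where $j^2\Xi=(\Xi,\nabla\Xi,\nabla^2\Xi)$ and $k$ depends only on $E$ and $\vartheta$.

By \eqref{nonzero}, $k$ is holomorphic and bounded in its last two arguments when $\mu$ is near the complex disc $|\mu|\le q$ and the jet is in a fixed complex neighborhood of the jet of the identity. This holds uniformly in $W$. The size of this neighborhood determines our choice of $\nu$. If $w$ is also harmonic near $\overline B(0,q_1)$, then \eqref{green} extends to complex $|\mu|\le q$ by analytic continuation.

\textbf{c)} Let $Y=\vY(t,x)$ and write $W=(W',W_{d+1})$. We apply \eqref{green} with
\begin{gather*}
w(Z)=v(t',Y-\lambda\ve+\lambda Z),\qquad\mu=1-\frac{\sigma+\zeta}{\lambda},\\
\Xi(W)=\frac{\vY(t+\tau,x+\lambda W')-\vY(t,x)}{\lambda}+W_{d+1}\ve .
\end{gather*}
Then $w(\mu\ve)$ is the quantity \eqref{values}, and
$$
w(\Xi(W))=F\big(t+\tau,\,x+\lambda W',\,\lambda(W_{d+1}-1)\big).
$$
The formula for $\Xi$ makes sense for every $\vY\in\mathcal U$. The jet $j^2\Xi(W)$ is an affine function of $\vY$. Since $|\tau|\le\lambda^\gamma\le\ell^{\gamma-1}\lambda$, it differs from the jet of the identity by at most $C\nu$. As a function of $(t,x)\in Q_1$, its $\cB^0$ norm is at most $C(1+\|\vY\|)$. These bounds are uniform in $(\sigma,\omega,\zeta,W)$.

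We define $\cK(\vY)F$, for arbitrary $\vY\in\mathcal U$ and $F\in\cB^0$, as the integral over $(\sigma,\omega,\zeta,W)$ of
$$
k\big(W,\mu,j^2\Xi(W)\big)\,F\big(t+\tau,x+\lambda W',\lambda(W_{d+1}-1)\big),
$$
with respect to the product of $dW$ and of the measure of step a). Property (ii) holds by construction. The integrand has $\cB^0$ norm at most $C(1+\|\vY\|)\|F\|_0$, which gives (i). Finally $\cK$ is locally bounded, and $(\cK(\vY)F)(t,x)$ is holomorphic in $\vY$ for all $F$, $t$, $x$. By Cauchy's formula, $\cK$ is holomorphic.
\end{proof}

\subsection{An abstract lemma}

We shall use a version of the analytic implicit function theorem which needs only an a priori estimate.

\begin{lemm}\label{ift}
Let $\cE,\cE'$ be complex Banach spaces, and let $\cF\colon\xC^d\times\cE\to\cE'$ be holomorphic near the origin. Assume that $L=\partial_w\cF(0,0)$ satisfies $\|w\|\le C_0\|Lw\|$. Let $h\mapsto w(h)\in\cE$ be $C^\infty$ near $0\in\xR^d$, with $w(0)=0$ and $\cF(h,w(h))=0$. Then $\|\partial_h^\alpha w(0)\|\le C^{|\alpha|+1}\alpha!$ for some $C$.
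\end{lemm}

\begin{proof}
Write $\cF(h,w)=Lw+\sum'h^\alpha\cF_{\alpha,k}(w,\dots,w)$, where $\sum'$ omits the indices $(\alpha,k)=(0,0)$ and $(0,1)$. The $k$-linear maps $\cF_{\alpha,k}$ have norm at most $K^{|\alpha|+k}$ for some $K$. Let $w_\alpha=\partial_h^\alpha w(0)/\alpha!$. Identifying Taylor coefficients expresses $Lw_\alpha$ in terms of the $w_\beta$ with $|\beta|<|\alpha|$. By induction, $\|w_\alpha\|\le W_\alpha$, where $W(h)=\sum W_\alpha h^\alpha$ is the formal solution of the scalar equation
$$
W=C_0{\sum}'K^{|\alpha|+k}h^\alpha W^k,\qquad W(0)=0.
$$
This series converges, by the usual implicit function theorem.
\end{proof}

\subsection{Proof of Proposition~\ref{anx}}

\textbf{a) The system.} On $Q_0\times[-\ell,0]$ set
$$
V(t,x,z)=\phi(t,x,\eta(t,x)+z),\qquad D=(\nabla-\nabla\eta\,\partial_z,\ \partial_z),
$$
so that $D$ is the expression of $\nabla_X$ in these coordinates. Let $\sigma_0$ be a small number, to be chosen later. By Proposition~\ref{elim}, the traces on $\Sigma$ of $\nabla_X\partial_t\phi$ and $\partial_t^2\phi$ are
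\begin{equation}\label{T}
T_1=A_1(t,\vY_0)+\cK_1(\vY_0)\,\partial_z^2DV,\qquad T_2=A_2(t,\vY_0)+\cK_2(\vY_0)\,\partial_z^3V,
\end{equation}
on a small closed cylinder $Q'$ around the origin, which depends on $\sigma_0$. The trace of $\nabla_X\cP$ is
$$
\Pi=T_1+\big((DV\cdot D)DV\big)|_{z=0}+\vg.
$$
Let $\ve_1,\dots,\ve_d$ be the horizontal basis vectors. By \eqref{ww} and \eqref{diff}, for $(t,x)\in Q'$,
\begin{equation}\label{sys}
\left\{
\begin{aligned}
&D\cdot DV=0&&\text{for }-\ell\le z\le0,\\
&(-\nabla\eta,1)\cdot DV=N&&\text{for }z=0,\\
&V=\phi(t,\vY_0-\ell\ve)&&\text{for }z=-\ell,\\
&\cM\partial_i\eta=(\ve_i+\partial_i\eta\,\ve)\cdot\Pi&&(1\le i\le d),\\
&\cM N=T_2+DV|_{z=0}\cdot T_1+N\,\ve\cdot\Pi-c'(t),\\
&\partial_t\eta=N.
\end{aligned}
\right.
\end{equation}
We regard \eqref{sys}, with $T_1,T_2$ defined by \eqref{T}, as a system for $(\eta,N,V)$. In the third line $\phi$ is a given function, holomorphic near $(0,-\ell\ve)$. In the fifth line $c'$ is a given continuous function.

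\smallbreak
\textbf{b) The parameter.} Let $Q''=\{|t|\le\rho,\ |x|\le\rho\}$ be contained in the interior of $Q'$, and let $\chi\in C_0^\infty(Q'')$ be equal to $1$ near the origin. For small $h\in\xR^d$, set
$$
f^h(t,x,z)=f(t,x+h\chi(t,x),z).
$$
Then $(\nabla f)^h=\nabla^hf^h$, where $\nabla^h=(I+\nabla\chi\otimes h)^{-1}\nabla$ depends holomorphically on $h$.

The map $\vY^h=(x+h\chi,\eta^h)$ belongs to $\mathcal U$ and is another parametrization of $\Sigma$. Moreover $V^h=\phi(t,\vY^h+z\ve)$. So Proposition~\ref{elim} applies to $\vY^h$, with the same $A$ and $\cK$. It follows that $(\eta^h,N^h,V^h)$ solves \eqref{T}--\eqref{sys} with three changes: $\nabla$ is replaced by $\nabla^h$, $\vY_0$ is replaced by $(x+h\chi,\eta^h)$, and the last line becomes
$$
\partial_t\eta^h=N^h+(\partial_t\chi)\,h\cdot\nabla^h\eta^h.
$$

Let $\cE$ be the space of triples $w=(w_1,w_2,w_3)$, where $w_1,w_2$ are functions on $Q_0$ and $w_3$ is a function on $Q_0\times[-\ell,0]$, which vanish for $(t,x)\notin Q''$ and satisfy
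$$
\|w\|_\cE=\|w_1\|_3+\|\partial_tw_1\|_0+\|w_2\|_2+\|w_3\|_3<+\infty .
$$
Substitute $(\eta,N,V)+w$ for $(\eta^h,N^h,V^h)$ in the modified system, and let $\cF(h,w)$ be the difference of the two sides on $Q'$. We measure the six lines in $\cB^1$, $\cB^2$, $\cB^3$, $\cB^0$, $\cB^0$ and $\cB^0$ respectively.

The local terms are analytic functions of derivatives of the unknowns, and the nonlocal terms are holomorphic by Proposition~\ref{elim}. Hence $\cF$ is holomorphic near the origin. Furthermore
$$
w(h)=(\eta^h-\eta,\ N^h-N,\ V^h-V)
$$
is a $C^\infty$ function of $h$ with values in $\cE$, by Proposition~\ref{smooth}, and $\cF(h,w(h))=0$.

\smallbreak
\textbf{c) The a priori estimate.} Let $L=\partial_w\cF(0,0)$, with components $L_1,\dots,L_6$, and set
$$
\|w\|_-=\|w_1\|_2+\|w_2\|_1+\|w_3\|_2.
$$
Since $w$ vanishes for $|x|\ge\rho$, we have $\|w\|_-\le C\rho^{1/2}\|w\|_\cE$. Below, $C$ is independent of $\sigma_0$ and $\rho$, while $C(\sigma_0)$ is independent of $\rho$.

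By Proposition~\ref{elim}\,(i) and Cauchy's inequality, the differentials of $T_1$ and $T_2$ in the direction $w$ have $\cB^0$ norm at most $C\sigma_0^{1/2}\|w\|_\cE+C(\sigma_0)\|w_1\|_0$. At $w=0$, $T_1$ and $T_2$ are the traces of $\nabla_X\partial_t\phi$ and $\partial_t^2\phi$, so they are bounded independently of $\sigma_0$. Apart from $\cM\nabla w_1$ and $\cM w_2$, all remaining terms in $L_4w$ and $L_5w$ are bounded by $C\|w\|_-$. Hence
$$
\|L_4w-\cM\nabla w_1\|_0+\|L_5w-\cM w_2\|_0\le C\sigma_0^{1/2}\|w\|_\cE+C(\sigma_0)\|w\|_-.
$$
We apply Schauder's interior estimate at each time, and use $L_6w=\partial_tw_1-w_2$. This gives
\begin{equation}\label{est1}
\|w_1\|_3+\|w_2\|_2+\|\partial_tw_1\|_0\le C\|Lw\|+C\sigma_0^{1/2}\|w\|_\cE+C(\sigma_0)\|w\|_-.
\end{equation}
The first three components satisfy
\begin{multline*}
\|L_1w-D\cdot Dw_3\|_1+\|L_2w-(-\nabla\eta,1)\cdot Dw_3|_{z=0}\|_2\\
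+\|L_3w-w_3|_{z=-\ell}\|_3\le C\big(\|w_1\|_3+\|w_2\|_2\big).
\end{multline*}
Schauder's estimate in the slab, with an oblique condition at $z=0$ and a Dirichlet condition at $z=-\ell$, then gives
\begin{equation}\label{est2}
\|w_3\|_3\le C\big(\|Lw\|+\|w_1\|_3+\|w_2\|_2+\|w\|_-\big).
\end{equation}
Combining \eqref{est1} and \eqref{est2}, we obtain
$$
\|w\|_\cE\le C\|Lw\|+\big(C\sigma_0^{1/2}+C(\sigma_0)\rho^{1/2}\big)\|w\|_\cE .
$$
We choose first $\sigma_0$, then $\rho$, so small that the last term can be absorbed.

\smallbreak
\textbf{d) Conclusion.} Lemma~\ref{ift} now applies. For $\alpha\neq0$ we have $\partial_h^\alpha w(0)=\chi^{|\alpha|}\partial_x^\alpha(\eta,N,V)$. Since $\chi=1$ near the origin and $\psi=V|_{z=0}$, this proves Proposition~\ref{anx}.\qed

\section{Propagation of analyticity}\label{S5}

We now prove Theorem~\ref{main}. Clearly (iv) implies (i). We shall use that, if $\psi=\phi|_\Sigma$, then
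\begin{equation}\label{trace}
u|_\Sigma=(\nabla\psi-\mathfrak b\nabla\eta,\ \mathfrak b),\qquad \mathfrak b=\frac{\partial_t\eta+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2}.
\end{equation}
Thus $\eta$, $\partial_t\eta$ and $\psi$ determine the Cauchy data of $\phi$ on $\Sigma$.

\subsection{(ii) implies (iv)}

Fix a point of $\Sigma_{t_0}$ and take it as the origin, as in \S\ref{S4}. By Proposition~\ref{anx} and \eqref{trace}, the surface $\Sigma_t$ and the Cauchy data of $\phi(t,\cdot)$ are analytic in $x$, with bounds independent of $t$ near $0$. The Cauchy--Kovalevskaya theorem provides a ball $B$ centered at the origin and, for small $t$, uniformly bounded harmonic functions $\widetilde\phi(t,\cdot)$ on $B$ with these Cauchy data. By uniqueness for the Cauchy problem, $\widetilde\phi=\phi$ on $B\cap\Omega_t$.

The function $\widetilde\phi$ is continuous in $(t,X)$, by compactness of bounded families of harmonic functions and unique continuation. It is analytic in the fluid. Lemma~\ref{interior}, applied in the cylinder over $B$, shows that it is analytic near the origin. Finally $\eta$ is a $C^1$ solution of
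$$
\partial_t\eta+(\nabla\widetilde\phi)(t,x,\eta)\cdot\nabla\eta=(\partial_y\widetilde\phi)(t,x,\eta),
$$
with analytic initial value $\eta(0,\cdot)$. It is therefore analytic, by the method of characteristics.

\subsection{(i) implies (ii)}

Suppose that $\eta$ is analytic near $(t_0,x_0)$. Then $\phi(t_0,\cdot)$ solves a Neumann problem with analytic boundary and datum, so it is analytic up to the boundary \cite{Mo}. Hence $\psi(t_0,\cdot)$ is analytic near $x_0$. By \eqref{ww},
$$
\partial_t\psi=\mathfrak b\,\partial_t\eta-\mez\big(|\nabla\psi-\mathfrak b\nabla\eta|^2+\mathfrak b^2\big)-\vg\cdot(x,\eta)+H(\eta).
$$
Since $\eta$ is known, this is a Hamilton--Jacobi equation for $\psi$ with an analytic Hamiltonian. It has a local analytic solution with the same value as $\psi$ at $t_0$. The difference of the two solutions satisfies a homogeneous transport equation whose coefficients are continuous, and Lipschitz in $x$. It therefore vanishes near $(t_0,x_0)$.

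So the Cauchy data of $\phi$ are analytic in $(t,x)$. By the Cauchy--Kovalevskaya theorem, with $t$ as a parameter, and by uniqueness for the Cauchy problem, $\phi$ extends analytically near the point considered. This gives (ii).

\subsection{(ii) and (iii) are equivalent}

Let $\Psi(t,X)$ be the flow of $u$, with $\Psi(t_0,X)=X$. If (ii) holds, then $u$ is analytic near $\{t_0\}\times\Omega_{t_0}$ by Lemma~\ref{interior}, and so is $\Psi$.

Conversely, assume (iii). As in Lemma~\ref{interior}, Baire's theorem gives a ball $B$ such that $\Psi(\cdot,X)$ is holomorphic in a fixed disc around $t_0$, uniformly bounded for $X\in B$. On the other hand, $u$ is continuous, and harmonic in $X$. So for real $t$ near $t_0$, $\Psi(t,\cdot)$ is holomorphic and uniformly bounded in a fixed complex neighborhood of the center of $B$.

By Bernstein's theorem \cite{Br,Si}, a function of two groups of real variables which extends holomorphically in each group separately, with uniform domains and bounds, is analytic. Thus $\Psi$ is analytic near the center of $B$ and $t_0$, and so is $u=\partial_t\Psi\circ\Psi^{-1}$. This completes the proof of Theorem~\ref{main}.\qed

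\section{Unique continuation}\label{S6}

\subsection{Motionless patches}

We recall the regularity theorem for nonlinear elliptic systems \cite{ADN,Mo}, in the case we need. Let $U\in C^r$, $r>2$, be an $\xR^k$-valued function on a closed half ball of $\{z\le0\}$. Assume that it solves $k$ second order equations, and $k$ boundary conditions of order at most two on $\{z=0\}$, all analytic in their arguments. Freeze at the center the principal part of the linearized problem. Assume that it is properly elliptic, and that it has no non-zero bounded solution $e^{ix\cdot\xi}W(z)$ with $\xi\neq0$. Then $U$ is analytic up to the boundary near the center.

\begin{lemm}\label{still}
If $\partial_t\eta=0$ near a point, then $\eta$ is analytic near that point.
\end{lemm}

\begin{proof}
Near the point, $\eta=\eta(x)$ and the fluid domain does not move. We may assume that $2<r<3$. The difference quotients of $\phi$ in time are uniformly bounded, harmonic, and satisfy the homogeneous Neumann condition. By Schauder's estimate, their limit $\partial_t\phi$ is in $C^r$, is harmonic, and satisfies the same condition.

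Fix $t$. Let $\Theta(x,z)$ be harmonic in $\{z<0\}$ and locally $C^r$ up to the boundary, with $\Theta(x,0)=\eta(x)$ and $\partial_z\Theta>0$ near the point. Such a function is obtained by adding a large multiple of $z$ to the Poisson extension of a truncation of $\eta$. Set
$$
v=\phi(t,x,\Theta),\qquad v_1=(\partial_t\phi)(t,x,\Theta),\qquad
D=\Big(\nabla-\frac{\nabla\Theta}{\partial_z\Theta}\partial_z,\ \frac{1}{\partial_z\Theta}\partial_z\Big).
$$
Then $\Delta_{x,z}\Theta=0$ and $D\cdot Dv=D\cdot Dv_1=0$. On $\{z=0\}$,
$$
H(\Theta)=v_1+\mez|Dv|^2+\vg\cdot(x,\Theta),\qquad(-\nabla\Theta,1)\cdot Dv=(-\nabla\Theta,1)\cdot Dv_1=0.
$$
The principal part of the linearized system is triangular, with real second order elliptic operators on the diagonal. It is thus properly elliptic.

Consider a bounded exponential solution $(\dot\Theta,\dot v,\dot v_1)$ of the frozen problem. The principal part of the first boundary condition is $(M(\nabla\eta)\xi\cdot\xi)\,\dot\Theta=0$, so $\dot\Theta=0$. Then $\dot v$ and $\dot v_1$ solve homogeneous conormal problems, so they vanish too. By the theorem recalled above, $\Theta$ is analytic up to the boundary. Hence $\eta$ is analytic in $x$, and it does not depend on $t$.
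\end{proof}

\begin{proof}[Proof of Theorem~\ref{uc}]
Suppose that $\Sigma_t$ meets $\mathcal O$. By Lemma~\ref{still} and Theorem~\ref{main}, $\Sigma$ is analytic near every point of $\Sigma_t$. The normal velocity is then an analytic function on the connected analytic manifold $\Sigma_t$. It vanishes on a non-empty open subset, hence everywhere.
\end{proof}

\subsection{Proof of Corollary~\ref{holm}}

Solutions in the class \eqref{sob} are classical. Indeed, $\eta$ and $\psi$ are $C^1$, and they are bounded in $C^r$ for some $r>2$, by the Sobolev embedding. Schauder's estimate gives the same bound for $\phi$ near $\Sigma$. Moreover $\partial_t\phi$ is the variational harmonic extension of $\partial_t\psi-\mathfrak b\,\partial_t\eta\in C^0([0,T];H^{s-3/2})$, so it is continuous up to $\Sigma$, and \eqref{ww} holds; see \cite[\S2]{ABZ1} and \cite{ABZ2}.

The variational definition of $G(\eta)$ gives
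$$
\int\psi\,G(\eta)\psi\,dx=\int_{\Omega_t}|\nabla_X\phi|^2\,dX.
$$
Hence $G(\eta)$ is injective on $H^s(\xR^d)$. Note also that \eqref{zcs} is reversible, so the uniqueness theorem of \cite{ABZ1} holds in both time directions.

(a) By Theorem~\ref{uc}, $G(\eta)\psi=\partial_t\eta=0$ on $J\times\xR^d$ for some open interval $J$. Thus $\psi=0$ and $g\eta=H(\eta)$ there. Multiplying by $\eta$ and integrating, we find $\eta=0$. By uniqueness, the solution vanishes on $[0,T]$.

(b) Let $(\widetilde\eta,\widetilde\psi)$ be a second solution with $\widetilde\eta=\eta$ on $O$. By Theorem~\ref{main}, both elevations are analytic on $J\times\xR^d$ for some open interval $J$, and they agree on an open subset. So they agree on $J\times\xR^d$. Then $G(\eta)(\psi-\widetilde\psi)=0$, whence $\psi=\widetilde\psi$ on $J\times\xR^d$. We conclude again by uniqueness.\qed

\begin{rema}
Suppose that $\partial_t\eta+\mathbf c\cdot\nabla\eta=0$ on $O$ for a constant vector $\mathbf c$. Assumption \textbf{H)} and system \eqref{ww} are invariant under horizontal Galilean transformations, so Lemma~\ref{still} shows that $\eta$ is analytic on $O$. Thus (b) applies. By Theorem~\ref{uc}, the identity holds for all $x$ during a time interval: a surface which travels rigidly on a window travels rigidly everywhere.
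\end{rema}

\subsection{Proof of Corollary~\ref{damp}}

The energy
$$
\mathcal H=\int_{\xT^d}\Big(\mez\psi\,G(\eta)\psi+\frac g2\eta^2+\sqrt{1+|\nabla\eta|^2}-1\Big)\,dx
$$
is non-negative and satisfies $d\mathcal H/dt=-\int\chi_0(\partial_t\eta)^2\,dx$. Hence $\chi_0(\partial_t\eta)^2$ is integrable on $[0,+\infty[\,\times\xT^d$.

We may assume that $2+d/2<s'<s$. Let $t_n\to+\infty$, and consider the translates $(\eta,\psi-c_n)(t_n+\cdot)$, where $c_n$ is the mean of $\psi(t_n)$. On $[0,1]$ they are bounded in $H^{s+\mez}\times H^s$, and the equations bound their time derivatives in $L^2$. So a subsequence converges in $C^0([0,1];H^{s'+\mez}\times H^{s'})$.

The map $(\eta,\psi)\mapsto G(\eta)\psi$ is continuous from $H^{s'+\mez}\times H^{s'}$ to $H^{s'-1}$, so the limit $(\eta_\infty,\psi_\infty)$ solves the damped system. It also satisfies $\chi_0\partial_t\eta_\infty=0$. It is therefore a classical solution of the undamped system, motionless on $]0,1[\,\times\{\chi_0>0\}$.

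By Theorem~\ref{uc}, $G(\eta_\infty)\psi_\infty=\partial_t\eta_\infty=0$ everywhere. Thus $\nabla\psi_\infty=0$, and $H(\eta_\infty)-g\eta_\infty$ does not depend on $x$. Multiplying by $\eta_\infty$, which has mean zero, we obtain $\eta_\infty=0$. Since the sequence $(t_n)$ was arbitrary, the corollary follows.\qed

\end{document}
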